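\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=23mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Li}{\mathcal L}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{Step #1}:}}
\newcommand{\case}[1]{\medskip\noindent\underline{Case #1}:}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Stability and Quantization of Type II Blowup\\ for the Keller--Segel System without Symmetry}
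\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Keller--Segel system on $\R^d$, $d\ge11$, in both its doubly parabolic and its parabolic--elliptic form, with no symmetry assumption. For each integer $l\ge2$ we construct a Lipschitz manifold of initial data, of codimension $l-1$ in a space of nonradial functions, whose solutions concentrate the steady state at the scale
\[
\lam(t)\sim c_*(T-t)^{l/\gamma},\qquad \gamma=\tfrac12\bigl(d-2-\sqrt{(d-2)(d-10)}\bigr).
\]
The manifold contains data with nonnegative, compactly supported density. Conversely, we prove that any solution which concentrates a single steady state does so at one of these rates, unless its scale vanishes faster than every power of $T-t$. Thus the rates and the codimension known for radial parabolic--elliptic solutions are unchanged by nonradial perturbations and by the relaxation time of the chemical. Both results rest on a Liouville theorem for ancient solutions of the linearized system.
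\end{abstract}

\section{Introduction}

\subsection{Problem setup}
This paper concerns the Keller--Segel system \cite{KS} on $\R^d$, $d\ge11$, with relaxation time $\tau\ge0$:
\begin{equation}\label{KS}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla c),\qquad \tau\partial_tc=\Delta c+\rho .
\end{equation}
The unknowns are the cell density $\rho$ and the chemical concentration $c$. The system is doubly parabolic for $\tau>0$ and parabolic--elliptic for $\tau=0$. It is invariant under $(\rho,c)\mapsto(L^2\rho,c)(Lx,L^2t)$. Blowup at time $T$ is said to be of type II if $(T-t)\|\rho(t)\|_{L^\infty}$ is unbounded.

For all $\tau$, the system has the steady states $\bQ_\lam=(Q_\lam,W_\lam)$, $\lam\ge0$, where $Q_\lam=e^{W_\lam}=-\Delta W_\lam$. The state with $\lam=0$ is singular: $Q_0=2(d-2)|x|^{-2}$. For $\lam>0$ the function $W_\lam=W_1(\cdot/\lam)-2\log\lam$ is smooth and radial, and we normalize it by
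\[
W_\lam=W_0-(\lam/|x|)^\gamma+o(|x|^{-\gamma})\quad(|x|\to\infty),\qquad
\gamma=\tfrac12\bigl(d-2-\sqrt{(d-2)(d-10)}\bigr)\in(2,3].
\]
We ask at which rates a solution can concentrate $\bQ_\lam$, and how stable this behavior is.

\subsection{Background and related work}

\paragraph{Blowup for the Keller--Segel system.}
For $\tau=0$ and $d\ge11$, radial type II solutions were found by Mizoguchi and Senba \cite{MS}. Hou, Qin, Song and Wang \cite{HQSW} recently constructed radial solutions with $\lam(t)\sim c_*(T-t)^{l/\gamma}$ for every $l\ge2$. They proved stability of codimension $l-1$, in a topological sense, among radial data. Their paper is the starting point of this one. Both constructions use the scalar equation for the radial mass, which is unavailable for nonradial solutions and for $\tau>0$.

Still for $\tau=0$, nonradial stability is known for the planar type II regime \cite{CGMN22} and for self-similar blowup in three dimensions \cite{LZ,LSZ}. Other mechanisms include collapsing shells \cite{CGMN23}, rings \cite{HNS,BDPM} and anisotropic type I blowup \cite{CNNZ}. For $\tau>0$, precise radial blowup solutions are known in the plane \cite{HV97,Sch}. In higher dimensions Winkler \cite{W13,W20} proved that radial solutions in a ball can blow up and bounded their final profiles from above. We know of no earlier solution with an identified type II rate for $\tau>0$ and $d\ge3$.

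\paragraph{Type II blowup in supercritical equations.}
Quantized rates originate in the work of Herrero and Vel\'azquez \cite{HV94} on the semilinear heat equation. Matano \cite{Ma} and Mizoguchi \cite{Mi} classified the radial rates for that equation, under nonresonance conditions, by intersection arguments. Collot constructed Lipschitz manifolds of radial type II solutions for the wave equation \cite{Co18}, and nonradial type II solutions for the heat equation \cite{Co17}. The latter construction involves additional nonradial instabilities, and Collot asked whether they can produce new blowup mechanisms around the steady state through nonlinear resonances. We show that for \eqref{KS} the nonradial modes produce no new power rate and no additional codimension.

\subsection{Main results}
We identify two pairs $V=(\eta,\phi)$ if they have the same $\eta$ and $\nabla\phi$. Let $X$ be the space of pairs with $\eta,\nabla\phi$ continuous, with $-\Delta\phi=\eta$ if $\tau=0$, and with
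\[
\|V\|_X=\sup_{\R^d}\bigl(\jb x^{3/2}|\eta|+\jb x^{1/2}|\nabla\phi|\bigr)<\infty .
\]
Put $\Lambda V=(2\eta+x\cdot\nabla\eta,\,x\cdot\nabla\phi)$, and let $X^1$ have the norm $\|V\|_X+\|\Lambda V\|_X+\sum_i\|\partial_iV\|_X$. We say that a solution in $X$ blows up \emph{only at $x_*$} if the supremum above, taken outside any neighborhood of $x_*$, stays bounded up to the blowup time.

\begin{definition}\label{def:bubble}
A smooth solution of \eqref{KS} \emph{concentrates the steady state} at $(x_*,T)$ if there are functions $0<\lam(t)\to0$ and $x(t)\to x_*$ such that, with $y=x-x(t)$ and $\lam=\lam(t)$,
\begin{equation}\label{H}
(\lam+|y|)^2|\rho(x,t)-Q_\lam(y)|+(\lam+|y|)|\nabla c(x,t)-\nabla W_\lam(y)|\to0\quad\text{as }(x,t)\to(x_*,T^-).
\end{equation}
\end{definition}
The definition asks for no rate of convergence and no regularity of $\lam(t)$ or $x(t)$.

\begin{theorem}[Existence and nonradial stability]\label{thm1}
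Let $d\ge11$, $\tau\ge0$, and let $l\ge2$ be an integer. There are $U_0\in X^1$, linearly independent $\Theta_0,\dots,\Theta_{l-2}\in X^1$, a ball $B\subset X^1$ centered at $0$ and a Lipschitz map $(e_0,\dots,e_{l-2}):B\to\R^{l-1}$ with the following property. For every $h\in B$, the solution of \eqref{KS} with initial datum
\[
U_0+h+\sum_{k=0}^{l-2}e_k(h)\Theta_k
\]
blows up at a finite time $T$, only at one point $x_*$, and concentrates the steady state there with
\begin{equation}\label{rate}
\lam(t)=c_*(T-t)^{l/\gamma}(1+o(1)),\qquad c_*>0 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] The left side of \eqref{H} is $O\bigl((|x-x_*|^2+T-t)^{\theta/2}\bigr)$ for some $\theta>0$.
\item[(ii)] These data contain a Lipschitz submanifold of $X^1$ of codimension $l-1$.
\item[(iii)] This submanifold contains smooth data whose density is nonnegative and compactly supported.
\end{enumerate}
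\end{theorem}

\begin{theorem}[Quantization]\label{thm2}
Let $d\ge11$ and $\tau\ge0$. Let a solution of \eqref{KS}, defined for $(x,t)$ near $(x_*,T)$ with $t<T$, concentrate the steady state at $(x_*,T)$. If $\tau=0$, assume also that it is a solution in $X$ which blows up only at $x_*$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is an integer $l\ge2$ for which \eqref{rate} holds, and $x(t)$ is a polynomial up to an error $o(\lam(t))$.
\item[(ii)] $\lam(t)=O((T-t)^N)$ for every $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
In both theorems the blowup is of type II, and the final profile is asymptotic to $2(d-2)|x-x_*|^{-2}$. The coefficients $e_k(h)$ are the only small ones for which the solution obeys our bootstrap bound (Proposition~\ref{prop:trapped}). In this sense the codimension is exactly $l-1$. For $\tau>0$, Theorem~\ref{thm2} is local, so it applies in any domain at interior points.
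\end{remark}

\begin{remark}[What is not proved]
We do not know whether alternative (ii) of Theorem~\ref{thm2} occurs. That theorem does not cover type II mechanisms which violate \eqref{H}, such as collapsing shells. We do not treat $d=10$.
\end{remark}

\subsection{Notations}
In the proofs the blowup time is $0$ and $t<0$. We write
\[
r=|y|,\qquad s=(r^2+|t|)^{1/2},\qquad |V|_R=R^2|\eta|+R|\nabla\phi|,\qquad |V|=|V|_r .
\]
The line $r=0$ is the \emph{axis}. Convergence \emph{off the axis} means convergence that is uniform in time and locally uniform in $y\ne0$. We say that $V=O(s^\sigma)$ \emph{in the exterior} if $|V|\lesssim s^\sigma$ near $s=0$ on each set $\{r\ge\varepsilon s\}$, $\varepsilon>0$. To \emph{rescale $V$ by $R$ at time $t_0$} is to pass to $(R^2\eta,\phi)(Ry,t_0+R^2t)$. This preserves $|V|$.

The radial cutoff $0\le\chi\le1$ equals $1$ for $r\le1$ and $0$ for $r\ge2$. We let $G$ be the fundamental solution of $-\Delta$, and $D_zu(t)=u(t)-u(t-z)$. Finally,
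\[
a_k(t)=(e^{-t}-1)^k,\qquad b_l=2l-\gamma .
\]
Note that $b_l\ge1$ for $l\ge2$.

\subsection{Strategy of the proof}
\noindent\textbf{Step 1: The approximate profile.}
As in \cite{HV94}, we match $\bQ_\lam$ with a solution of the system linearized at $\bQ_0$. The radial solution $|t|^lr^{-\gamma}+\cdots$ gives $\lam^\gamma\simeq|t|^l$. Many nonradial solutions decay more slowly than this one, but apart from translations none of them is singular on the axis. They can therefore be absorbed, to any order, into an approximate singular solution with a moving center. This explains why they affect neither the rates nor the codimension. The construction is analogous to that of singular minimal surfaces near a cone \cite{CHS}.

\smallskip\noindent\textbf{Step 2: A Liouville theorem.}
The linearized free energy is coercive and log-convex in time. We deduce that ancient solutions of polynomial growth are polynomials in $t$, as is known for the heat equation \cite{LinZ,CM}. For $\tau=0$ we must also exclude harmonic fields with arbitrary time dependence. We do this by an estimate on finite differences in time.

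\smallskip\noindent\textbf{Step 3: Bootstrap and topological closure.}
We measure the remainder with a weight $(r+\lam)^{-\delta}$, where $\delta$ is slightly larger than $\gamma$. The scaling and translation modes of $\bQ_\lam$ decay too slowly for this weight, so no modulation equations are needed. We prove the main estimate by rescaling and contradiction, a method taken from \cite{Si,MP} and used for type II mean curvature flow in \cite{St}. A degree argument then selects finitely many constant parameters.

\smallskip\noindent\textbf{Step 4: Quantization.}
We expand an arbitrary concentrating solution order by order, by a best approximation argument of the kind used in \cite{Se}. The first singular radial term in the expansion determines $\lam$.

\section{Construction of approximate blowup profile}

\subsection{Structure of the linearized operator}
The following facts are classical \cite{JL}; see Appendix~\ref{appA}.

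\begin{lemma}[The steady state]\label{lem:W}
We have $Q_1<Q_0$ and $2+r\partial_rW_1>0$. For $r\ge1$ and $i\ge0$,
\[
|\nabla^i(W_1-W_0+r^{-\gamma})|\lesssim r^{-\gamma-2-i}.
\]
\end{lemma}

For a source $F=(f,f_0,g)$, the notation $\Li_\lam V=F$ stands for the linearized system
\begin{equation}\label{lin}
\partial_t\eta-\nabla\cdot(\nabla\eta-\eta\nabla W_\lam-Q_\lam\nabla\phi)=\nabla\cdot f+f_0,\qquad
\tau\partial_t\phi-\Delta\phi-\eta=g .
\end{equation}
When $\tau=0$ we always have $g=0$. Unless stated otherwise, a potential $\phi(y,t)$ is identified with the pair $(\tau\partial_t\phi-\Delta\phi,\phi)$. Then $\Li_0V=0$ becomes
\[
\mathcal H\phi:=H_0\phi+H_1\partial_t\phi+\tau\partial_t^2\phi=0,\qquad
H_0\phi=\nabla\cdot\bigl(Q_0\nabla(\phi+\Delta\phi/Q_0)\bigr),
\]
where $H_1$ is a rotation invariant second order operator, homogeneous of degree $-2$. If $Y$ is a spherical harmonic of degree $n$, then $H_0(r^\beta Y)=P_n(\beta)\tilde P_n(\beta)r^{\beta-4}Y$, with
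\[
P_n(\beta)=\beta^2+(d-2)\beta+2(d-2)-n(n+d-2),\qquad
\tilde P_n(\beta)=\beta^2+(d-4)\beta-n(n+d-2).
\]

\begin{lemma}[Indicial roots]\label{lem:roots}
The smaller roots of $P_n$ and $\tilde P_n$ are less than $-7/2$. The larger roots $\beta_n$ and $\tilde\beta_n$ increase to infinity with $n$, and
\[
\beta_0=-\gamma,\quad\beta_1=-1,\quad0<\beta_2<1,\quad\tilde\beta_0=0,\quad1<\tilde\beta_1<2,\quad
\tilde\beta_n-\beta_n\in(0,4)\setminus\{2\}.
\]
\end{lemma}
\begin{proof}
The smaller roots are at most $-(d-2)/2$ and $-(d-4)$, respectively. The particular values are checked by substitution. For $n\ge2$,
$\tilde P_n(\beta_n)=-2(\beta_n+d-2)<0<2\beta_n=\tilde P_n(\beta_n+2)$.
\end{proof}

Let $\beta\in\{\beta_n,\tilde\beta_n\}$. By the lemma, $P_n\tilde P_n$ does not vanish at $\beta+2j$ for $j\ge1$. So there are unique numbers $c_j$, with $c_0=1$, such that
\begin{equation}\label{series}
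\sum_{j\ge0}c_j\,a^{(j)}(t)\,r^{\beta+2j}Y
\end{equation}
formally solves $\mathcal H\phi=0$ for every function $a$.

\begin{definition}[Modes]
A \emph{mode} of \emph{degree} $\beta+2k$ is the finite sum \eqref{series} with $a=t^k$ and with $Y$ in a fixed basis of spherical harmonics. We discard those which give the zero pair, namely $\beta=0$ with $k=0$ or $\tau=0$. Let $\J$ be the span of the modes, $\J_{<\sigma}$ the span of those of degree less than $\sigma$, and $\Sigma$ the set of degrees.
\end{definition}

The modes are parabolically homogeneous and linearly independent on every open set of space-time. A mode of degree $b$ satisfies
\begin{equation}\label{modebound}
|J|\lesssim s^b(s/r)^\gamma .
\end{equation}
The spaces $\J_{<\sigma}$ have finite dimension, and $\Sigma\cap[0,\beta_2)=\emptyset$. We fix
\[
0<\kappa<\min(\beta_2,1/3).
\]
Let $\Psi[a]$ denote the series \eqref{series} with $\beta=-\gamma$ and $Y=1$. The next lemma is proved in Appendix~\ref{appA}.

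\begin{lemma}[Radial solutions]\label{lem:Psi}
The function $r^\gamma\Psi[a_k]$ is entire in $(t,r^2)$, with lowest order part $r^\gamma\Psi[(-t)^k]$. For $r\ge1$ and $|t|\le1$, the density of $\Psi[a_k]$ and all its derivatives are $O(r^{-4})$, and $\nabla\Psi[a_k]$ and all its derivatives are $O(r^{-3})$. The pairs $\Psi[a_k]|_{t=-1}$, $k\ge0$, are linearly independent on every annulus.
\end{lemma}

\subsection{Construction of the outer profile}
Given a curve $\xi(t)$, we use the variable $y=x-\xi(t)$, in which $\partial_t$ becomes $\partial_t^\xi=\partial_t-\dot\xi\cdot\nabla$. The \emph{residual} of a pair $(\rho,c)$ is the source $E=(0,E_1,E_2)$, where
\[
E_1=\partial_t^\xi\rho-\Delta\rho+\nabla\cdot(\rho\nabla c),\qquad E_2=\tau\partial^\xi_tc-\Delta c-\rho .
\]
Fix $N\ge1$. Let $J_1,J_2,\dots$ be the finitely many modes with $\beta\ne-\gamma$ and degree in $(0,N]$, and put $J_p=\sum p_iJ_i$. The part of $J_p$ that is homogeneous of degree $-1$ in $y$ has the form $-\xi_p(t)\cdot\nabla W_0$. This defines a polynomial curve $\xi_p$, linear in $p$, with $\xi_p(0)=0$. We always take $\xi=\xi_p$.

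We give the monomial $p^{\mathbf j}$ the weight $b(\mathbf j)=\sum_i\mathbf j_i\deg J_i$. Let $\mathcal P_b$ be the span of the functions $t^kr^\beta(\log r)^iY$ with integers $k,i\ge0$, $\beta\ge\beta_2$ and $\beta+2k=b$.

\begin{lemma}[Approximate singular solutions]\label{lem:formal}
There is a potential $\phi_p=\sum_{0<b(\mathbf j)\le N}p^{\mathbf j}\phi_{\mathbf j}$ with the following properties.
\begin{enumerate}
\item[(i)] Its linear part in $p$ is $J_p+\xi_p\cdot\nabla W_0$. Each $\phi_{\mathbf j}$ lies in $\mathcal P_{b(\mathbf j)}$, up to a multiple of $t^k$ when $b(\mathbf j)=2k$ is an even integer.
\item[(ii)] For $c=W_0+\phi_p$ and $\rho=\tau\partial_t^\xi c-\Delta c$, the function $r^4E_1$ is a finite sum of elements of $p^{\mathbf j}\mathcal P_{b(\mathbf j)}$ with $b(\mathbf j)>N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand $E_1$ in powers of $p$. The constant term vanishes. With the choice in (i), the linear term is $\mathcal HJ_p=0$. This choice has the required form, because the $r^{-1}$ terms cancel. For $|\mathbf j|\ge2$, the coefficient of $p^{\mathbf j}$ is $\mathcal H\phi_{\mathbf j}$ plus an expression in coefficients of lower weight. That expression lies in $r^{-4}\mathcal P_{b(\mathbf j)}$. Indeed $\mathcal P_b\mathcal P_{b'}\subset\mathcal P_{b+b'}$, and a term $t^k$ of $\xi_p$, which has weight $2k-1$, enters through $t^{k-1}r\in\mathcal P_{2k-1}$.

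It remains to see that $\mathcal H:\mathcal P_b\to r^{-4}\mathcal P_b$ is onto. On $r^\beta\R[\log r]Y$, the operator $r^4H_0$ acts as a nonzero differential operator in $\log r$ with constant coefficients, so it is onto. The other two terms of $\mathcal H$ lower the power of $t$, and we conclude by induction on that power.
\end{proof}

For $l\ge2$ and $\alpha\in\R$, the \emph{outer profile} $S[p,\alpha]=(\rho_S,c_S)$ is
\[
c_S=W_0+\chi\phi_p-\alpha\Psi[a_l],\qquad\rho_S=\tau(\partial_t-\chi\dot\xi_p\cdot\nabla)c_S-\Delta c_S .
\]
Both $S$ and its residual are polynomials in $(p,\alpha)$. Put $m_0=|\alpha|s^{2l}r^{-\gamma}$. Since $\mathcal H\Psi[a_l]=0$, Lemmas~\ref{lem:Psi} and \ref{lem:formal} give, for bounded $(p,\alpha)$ and $|t|\le1$,
\begin{equation}\label{Sbounds}
\begin{aligned}
&|S-\bQ_0|\lesssim|p|r^\kappa+m_0,&&r^4|E_1|+r^2|E_2|\lesssim|p|s^N+|p|r^\kappa m_0+m_0^2&&(r\le2),\\
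&|S-\bQ_0|\lesssim|\alpha|,&&r^3|E_1|+r|E_2|\lesssim|p|+\alpha^2&&(r\ge2).
\end{aligned}
\end{equation}
These bounds hold term by term in $(p,\alpha)$. They persist under $r\nabla$ and $r^2\partial_t$ for $r\le2$, and under $\nabla$ and $\partial_t$ for $r\ge2$.

Suppose that $p'$ involves only modes of one degree $b$, and write each profile in the fixed variable $x$. Every nonlinear monomial that contains $p'$ has weight greater than $b+\kappa$. Also $\xi_p=O(s^2)$ and $\xi_{p'}=O(s^{b+1})$. Taylor's formula therefore gives
\begin{equation}\label{update}
S[p+p',0]-S[p,0]=J_{p'}+O(s^{b+\kappa})\quad\text{in the exterior}.
\end{equation}

\subsection{Construction of the blowup profile}\label{sec:glue}
Fix $l\ge2$ and take $N=b_l+1$. Choose $\theta\in(0,\frac1{10}]$ so small that
\[
\sigma=b_l+\theta(b_l+1)\quad\text{satisfies}\quad\sigma\le b_l+\kappa,\qquad(b_l,\sigma]\cap(\Sigma\cup\mathbb Z)=\emptyset .
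\]
Put $\delta=\gamma(1+\theta)\in(\gamma,\frac72)$. For $0<\alpha\ll1$ and $-1\le t<0$, set
\[
\lam_\alpha=(\alpha a_l(t))^{1/\gamma},\qquad\bar r=r+\lam_\alpha,\qquad m=\alpha s^{2l}\bar r^{-\gamma},\qquad
\omega=s^\sigma(s/\bar r)^\delta\jb y^{1/2-\sigma}.
\]
Then
\begin{equation}\label{omega}
m\lesssim1\ \text{ and }\ \omega\simeq s^\theta(m/\alpha)^{1+\theta}\quad(r\le2),\qquad\omega\simeq r^{1/2}\quad(r\ge1).
\end{equation}
With $\check r=\min(\bar r,1)$, and with suprema over $\R^d\times[-1,t_*]$ (over $t<0$ if $t_*=0$), define
\[
\|V\|_{t_*}=\sup\frac{|V|_{\bar r}}\omega,\qquad
\|F\|_{t_*}=\sup\frac{\bar r^2\check r|f|+\bar r^2\check r^2|f_0|+\bar r\check r|g|}\omega .
\]
The \emph{blowup profile} $\bar U[p,\alpha]=(\bar\rho,\bar c)$ is given, with $\lam=\lam_\alpha$, by
\[
\bar c=W_\lam+(1-\chi(y/\lam))\,(c_S-W_0+\lam^\gamma r^{-\gamma}),\qquad
\bar\rho=\tau(\partial_t-\chi\dot\xi_p\cdot\nabla)\bar c-\Delta\bar c .
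\]
For $r\ge2\lam$ we have $\bar c=c_S+w$, where by Lemma~\ref{lem:W}
\begin{equation}\label{w}
w=W_\lam-W_0+\lam^\gamma r^{-\gamma},\qquad
|(r\partial_r)^i(t\partial_t)^j(\alpha\partial_\alpha)^kw|\lesssim(\lam/r)^{\gamma+2}.
\end{equation}

\begin{proposition}[Approximate profile]\label{prop:profile}
For $|p|\le\alpha\ll1$, the profile $\bar U$ and its residual $E$ satisfy
\begin{gather}
|\bar U-\bQ_{\lam_\alpha}|_{\bar r}\lesssim\alpha^{2/3}\min(s,1)^\kappa,\qquad
|\partial_p\bar U|_{\bar r}\lesssim1,\qquad|\partial_\alpha\bar U|_{\bar r}\lesssim\min(\alpha^{-1},1+\bar r^{-\gamma}),\label{Ubar}\\
\|E\|_0\lesssim\alpha^{4/3}+|p|,\qquad\|\partial_pE\|_0\lesssim1,\qquad\|\partial_\alpha E\|_0\lesssim\alpha^{1/3}.\label{Ebar}
\end{gather}
As $\alpha\to0$, the differentials of $\bar U$ and $E$ in $(p,\alpha)$ converge off the axis to those of $S$ and its residual at $(0,0)$.
\end{proposition}

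\begin{proof}
\step1 Let $p=0$ and $r\le2$. Put $\nu=m^{1/\gamma}\bar r/s=(\alpha s^{b_l})^{1/\gamma}$. For $r\ge\lam$, Lemma~\ref{lem:Psi} gives $\alpha\Psi[a_l]-\lam^\gamma r^{-\gamma}=O(mr^2/s^2)$. Also $\partial_tW_\lam=O(m/s^2)$. Hence
\[
|\bar U-\bQ_\lam|_{\bar r}\lesssim m\bar r^2/s^2=m^{1-2/\gamma}\nu^2\lesssim\nu^2\lesssim\alpha^{2/3}s^\kappa .
\]
Where $r\le\sqrt{|t|}$, a space derivative costs $\bar r^{-1}$ and a time derivative costs $s^{-2}$. Since $\bQ_\lam$ is a steady state, $\bar r^4|E_1|\lesssim m\bar r^2/s^2$ there.

Where $r\ge2\lam$, we use $l\ge2$ to get $(\lam/r)^{\gamma+2}\lesssim m^{1+2/\gamma}(|t|/s^2)^2$. The residual contains at most two time derivatives of $w$. So \eqref{Sbounds} and \eqref{w} give $r^4|E_1|\lesssim m^{1+2/\gamma}$ there. Wherever only one of these two bounds applies, it is the smaller one up to a constant. Taking their geometric mean,
\[
\bar r^4|E_1|\lesssim m\nu=\alpha^{1+1/\gamma}s^{b_l(1+1/\gamma)}(s/\bar r)^\gamma\lesssim\alpha^{4/3}\omega .
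\]

\step2 Let $p\ne0$ and $r\le2$. The terms that contain $p$ change $\bar U$ by $O(|p|s^\kappa)$. For $r\le2\lam$, where $m\simeq1$, they change $\bar r^4E_1$ by the same amount. For $r\ge2\lam$ they add the residual of $S[p,0]$, which has size $|p|s^N$, and cross terms. Each cross term contains a factor $\phi_p$ or $\dot\xi_p$ and a factor $w-\alpha\Psi[a_l]$, so it has size $|p|s^\kappa m$. Finally $s^N\lesssim\omega$ and $s^\kappa m\lesssim\alpha\omega$. The component $E_2=-\tau(1-\chi)\dot\xi_p\cdot\nabla\bar c$ is supported in $r\ge1$ and is $O(|p|/r)$.

\step3 For $r\ge2$ the estimates follow directly from \eqref{Sbounds} and \eqref{w}. In all regions, $\partial_p$ removes a factor $|p|$, while $\alpha\partial_\alpha$ preserves each bound and annihilates the residual of $S[p,0]$. In addition $|\alpha\partial_\alpha\bar U|_{\bar r}\lesssim m$ for $r\le2$. This proves \eqref{Ubar} and \eqref{Ebar}. The last assertion holds because the terms containing $w$ or $\alpha\partial_\alpha w$ are $O(\alpha^{5/3})$ off the axis.
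\end{proof}

\section{Control of the linearized flow}

We first recall the \emph{interior estimates} for \eqref{lin}. The density solves a heat equation whose right side is a divergence plus $f_0$, and $(\tau\partial_t-\Delta)\nabla\phi=\nabla(\eta+g)$. So the standard estimates for the heat and Laplace equations apply alternately, on backward cylinders of radius $R\le(r+\lam)/2$. They give the following.
\begin{itemize}
\item Bounds for $V$ and $F$ imply H\"older bounds for $\eta$ in $(y,t)$ and for $\nabla\phi$ in $y$. If $\tau>0$, then $\nabla\phi$ is also H\"older in $t$.
\item With coefficients and sources smooth in $y$, each $y$-derivative costs $R^{-1}$. This remains true in the presence of the quadratic term of \eqref{KS}, if $|V|_R$ is bounded.
\item If $\tau>0$ and $F=0$, each time derivative costs $R^{-2}$.
\end{itemize}

\subsection{A Liouville theorem}
In this subsection $\lam\ge0$ is constant and $\delta\in(\gamma,\frac72)$ is arbitrary. Let $\Omega_\lam=\R^d$ for $\lam>0$ and $\Omega_0=\R^d\setminus\{0\}$. We consider the growth condition
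\begin{equation}\label{growth}
|V|_{r+\lam}\le C(1+s)^K(r+\lam)^{-\delta}.
\end{equation}
For $\tau=0$ we need a further condition: there are $k\ge0$, $\vartheta<1$ and $K'$ such that
\begin{equation}\label{far}
|\nabla^iD_z^kV|\le C_i\jb t^{K'}r^{\vartheta-i}\qquad\text{for }r^2\ge|t|+k+1,\quad0<z\le1,\quad i\ge0.
\end{equation}
For ancient solutions of $\Li_\lam V=0$ with $K<\delta+1$, the interior estimates give \eqref{far} with $k=0$.

\begin{proposition}[Ancient solutions]\label{prop:liouville}
Let $\Li_\lam V=0$ on $\Omega_\lam\times(-\infty,t^+)$, where $t^+\le0$. Assume \eqref{growth}, and also \eqref{far} if $\tau=0$. Then $V$ is a polynomial in $t$. Moreover:
\begin{enumerate}
\item[(i)] if $\lam=0$, then $V\in\J$;
\item[(ii)] if $K=0$, then $V=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Decay of high time derivatives. Convolve $V$ in time with a smooth kernel supported in $(0,1)$. All time derivatives of the result satisfy the hypotheses. Apply $D_z^k$, with $k=0$ if $\tau>0$, and call the resulting solution $V'$. We claim that for some $K''$, all large $j$ and all $i$,
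\begin{equation}\label{decay}
|\nabla^i\partial_t^jV'|_{r+\lam}\lesssim\jb t^{K''}(r+\lam)^{-i}\min\bigl((r+\lam)^{-\delta},(r+\lam)^{-d/2}\bigr).
\end{equation}
If $r\le1$ or $\tau>0$, this follows from the interior estimates.

Let $\tau=0$ and $r\ge1$. By the interior estimates, \eqref{far} extends to all $r\ge1$ with a larger $K'$. Thus $\partial_t^jV'$ has growth exponent $\vartheta$ for every $j$. The first equation of \eqref{lin} improves the bound for the density of $\partial_t^{j+1}V'$ by a factor $r^{-2}$. The field $\nabla\partial_t^{j+1}\phi'$ vanishes at infinity, and a singularity of order $r^{-1-\delta}$ at the origin is removable. So this field equals $\nabla G*\partial_t^{j+1}\eta'$. Hence one more time derivative replaces $\vartheta$ by $\max(\vartheta-2,-d/2)$. Iteration gives \eqref{decay}.

\step2 Log-convexity of the energy. For solutions obeying \eqref{decay}, normalize $\phi$ to vanish at infinity. Put $Q=Q_\lam$ and $\mu=\eta/Q-\phi$, so that $\partial_t\eta=\nabla\cdot(Q\nabla\mu)$. Define
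\[
\E(V,\tilde V)=\int Q\mu\tilde\mu+\nabla\phi\cdot\nabla\tilde\phi-Q\phi\tilde\phi .
\]
This form is positive definite by Hardy's inequality, because $r^2Q\le2(d-2)<(d-2)^2/4$. For two solutions, integration by parts gives
\[
\E(\partial_tV,\tilde V)=\int\tilde\mu\,\partial_t\eta-\partial_t\phi\,(\Delta\tilde\phi+\tilde\eta)
=-\int Q\nabla\mu\cdot\nabla\tilde\mu+\tau\,\partial_t\phi\,\partial_t\tilde\phi .
\]
The boundary terms vanish at infinity by \eqref{decay}. At the origin they are $O(r^{d-4-2\delta})$, and $2\delta<7\le d-4$. So $\partial_t$ is symmetric and nonpositive for $\E$.

Let $Z=\partial_t^jV'$ with $j$ large, and put $\E(t)=\E(Z,Z)$. Then $\E'=2\E(\partial_tZ,Z)\le0$ and $\E''=4\E(\partial_tZ,\partial_tZ)$. Thus $\E'^2\le\E\E''$, and $\log(1+\E)$ is convex and nonincreasing. It is $O(\log|t|)$ as $t\to-\infty$, so it is constant. Hence $\partial_tZ=0$. Dividing by $z^k$, letting $z\to0$ and removing the convolution, we get $\partial_t^{j+k+1}V=0$.

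\step3 Proof of (i). The potential can be chosen polynomial in $t$, with coefficients that are $O(r^{-\delta})$ at the origin and of polynomial growth at infinity. The top coefficient is annihilated by $H_0$. Expand it in spherical harmonics. By Lemma~\ref{lem:roots}, it is a finite combination of the functions $r^{\beta_n}Y$ and $r^{\tilde\beta_n}Y$. Subtracting the corresponding sums \eqref{series} lowers the degree in $t$, and (i) follows by induction.

\step4 Proof of (ii). Now $V$ is bounded in time, hence stationary. If $\lam=0$, no nonzero element of $\J$ is $O(r^{-\delta})$ at infinity, so $V=0$. Let $\lam>0$ and normalize $\phi=O(r^{-\delta})$. Then $\Delta\phi+\eta=0$ and $\nabla\cdot(Q\nabla\mu)=0$. The maximum principle gives $\mu=0$, so $\Delta\phi+Q\phi=0$. The function $\psi=2+r\partial_rW_\lam\simeq\jb y^{-\gamma}$ is a positive solution of the same equation. Since $\phi/\psi\to0$ at infinity, the maximum principle gives $\phi=0$.
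\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $\Li_\lam V_n=F_n$ for $t_n^-<t<t_n^+$, on domains that exhaust $\Omega_\lam$. Here $t_n^-\to t^-\ge-\infty$, $t_n^+\to t^+\le0$, and $F_n\to0$ locally uniformly. Suppose that on each compact set \eqref{growth} holds for large $n$, with fixed constants. If $t^->-\infty$, assume that $V_n(t_n^-)\to0$ locally uniformly. If $\tau=0$, assume either that $K<\delta+1$, or that $t^-=-\infty$ and \eqref{far} holds in the same sense as \eqref{growth}.

Then a subsequence converges locally uniformly, up to the ends of the time intervals, to a solution $V$ to which Proposition~\ref{prop:liouville} applies. If $t^->-\infty$, then $V=0$.
\end{lemma}

\begin{proof}
If $t^->-\infty$, extend $V_n$ by zero to earlier times. The heat flow of the localized initial values tends to zero uniformly, and after subtracting it the interior estimates hold across $t_n^-$. So in all cases a subsequence of $\eta_n$ converges locally uniformly to some $\eta$. If $\tau>0$, the same is true of $\nabla\phi_n$.

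Let $\tau=0$, and put $k=0$ if $K<\delta+1$. Take any $t_n\to t$ and $z_n\to z\in[\frac12,1]$. The fields $D_{z_n}^k\nabla\phi_n(\cdot,t_n)$ are equicontinuous. Each of their limits is a gradient with divergence $-D_z^k\eta$, has at most a removable singularity, and vanishes at infinity. It therefore equals $\nabla G*D_z^k\eta$. So $D_z^k\nabla\phi_n$ converges locally uniformly in $(y,t,z)$. Now $\nabla\phi_n-D_z^k\nabla\phi_n$ is a combination of the terms $\nabla\phi_n(y,t-jz)$, $1\le j\le k$, whose averages over $z\in[\frac12,1]$ are equicontinuous in $(y,t)$. Hence a subsequence of $\nabla\phi_n$ converges locally uniformly.

The limit is an ancient solution satisfying the hypotheses of Proposition~\ref{prop:liouville}. If $t^->-\infty$, it is a polynomial in $t$ that vanishes for $t<t^-$.
\end{proof}

\subsection{The far field in the parabolic--elliptic case}
This subsection is needed only for $\tau=0$, where it provides \eqref{far}. Fix $\sigma>0$, $0<R_0\le\frac12$ and a final time $t_*\le0$. Put $\hat r=\min(r,1)$.

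\begin{definition}[Tame functions]
A function $u$ is \emph{tame of size} $\Xi(r)$ if for all $i,j\ge0$
\[
|\nabla^iD_z^ju|\le C_{ij}\,\Xi(r)\,\hat r^{-i}(R/\hat r)^{\min(2j,\sigma)}
\quad\text{whenever }t<t_*,\ \ |t|+jz\le R^2,\ \ R\le\min(r,R_0).
\]
A pair is \emph{$(b,M)$-tame} if $\eta$ and $\nabla\phi$ are tame of sizes $M\hat r^{b-2}\jb y^{-3/2}$ and $M\hat r^{b-1}\jb y^{-1/2}$.
\end{definition}

By the Leibniz rule for differences, a product of tame functions is tame, and the sizes multiply. A function with $|\nabla^i\partial_t^ju|\lesssim\Xi\,\hat r^{-i-2j}$ for all $i,j$ is tame of size $\Xi$.

\begin{lemma}\label{lem:tame}
Let $b\in(\sigma-1,\sigma]$ be positive and not an integer. Let $\iota\in\{0,1\}$ and $\iota M\lesssim1$. Suppose that, for $r\ge\sqrt{|t|}$,
\[
\partial_t\eta=\Delta\eta-\nabla\cdot(B\eta+A\nabla\phi+\iota\eta\nabla\phi)+f_0,\qquad-\Delta\phi=\eta,
\]
where $A$, $B$ and $f_0$ are tame of sizes $\hat r^{-2}\jb y^{-1}$, $\hat r^{-1}$ and $M\hat r^{b-4}\jb y^{-3/2}$. If $V$ obeys the bounds of a $(b,M)$-tame pair for $j=0$, then it is $(b,M)$-tame. The constants do not depend on $M$ or $t_*$.
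\end{lemma}

The proof is in Appendix~\ref{appB}. In each application we know that $|V|\lesssim M\hat r^b\jb y^{1/2}$ on the larger region $r\ge s/10$, and the bounds for $j=0$ then follow from the interior estimates.

\begin{remark}\label{rem:tame}
Let $V_n$ be $(\sigma,M_n)$-tame with uniform constants, and let $R_n\to0$. Rescale $V_n$ by $R_n$ at time $0$ and divide by $M_nR_n^\sigma$. The result satisfies \eqref{far} as required in Lemma~\ref{lem:compact}, with $2k\ge\sigma$, $\vartheta=0$ and $K'=\sigma/2$. To see this, take $R=R_n(|t|+k)^{1/2}$ in the definition, where $t$ is the rescaled time.
\end{remark}

\section{The bootstrap argument}

\subsection{Setup of the equation}
We return to the notation of Section~\ref{sec:glue}. In polynomially weighted sup norms, $\nabla e^{t\Delta}$ has norm $O(t^{-1/2})$ for $t\le1$. So Duhamel's formula gives a unique local solution of \eqref{KS} in $X$. It depends continuously on the datum, is smooth for later times, and continues while its norm is bounded. For data in $X^1$ it is continuous in $X$ under translations in space and time.

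Let $\eps=\alpha^{5/4}$, and let $U_0=\bar U[0,\alpha]|_{t=-1}$. For $k\le l-2$, cut off $\Psi[a_k]|_{t=-1}$ at $r\simeq\alpha^{1/\gamma}$ and at $r\simeq1/\alpha$. If $\tau>0$ we cut off $\eta$ and $\nabla\phi$. If $\tau=0$ we cut off the potential, normalized to vanish at infinity. This gives smooth radial pairs $\Theta_k\in X^1$ of compact support, with
\begin{equation}\label{Theta}
|\Theta_k|_{\bar r}+|\Lambda\Theta_k|_{\bar r}+\bar r|\nabla\Theta_k|_{\bar r}\lesssim1+\bar r^{-\gamma}\lesssim\alpha^{-1}\qquad(t=-1).
\end{equation}
The parameters are
\[
q=(e_0,\dots,e_l,x_0,p),\quad|q|\le\eps,\qquad\text{and}\qquad h\in X^1,\quad\|h\|_{X^1}\le\eps^2.
\]
Here $x_0\in\R^d$, and $p$ involves only the modes of degree at most $b_l$. Write $\mathcal R_{L,x_0}(\rho,c)=(L^2\rho,c)(L(\cdot+x_0))$. Let $U^{q,h}$ be the solution of \eqref{KS} with
\[
U^{q,h}(-1)=\mathcal R_{L,x_0}\Bigl(U_0+h+\sum_{k\le l-2}e_k\Theta_k\Bigr),\qquad L=1+e_{l-1}/\alpha .
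\]
Thus $e_{l-1}$ and $x_0$ act by symmetries, while $e_l$ and $p$ do not enter the datum. In the variable $y=x-\xi_p(t)$, define
\[
V=U^{q,h}-\bar U[p,\alpha+e_l].
\]
With $E$ the residual of this profile, the remainder solves
\begin{equation}\label{Veq}
\begin{gathered}
\Li_{\lam_\alpha}V=-E+(f,0,g),\qquad g=\tau\dot\xi_p\cdot\nabla\phi,\\
f=\dot\xi_p\eta-\eta\nabla(\bar c-W_{\lam_\alpha})-(\bar\rho-Q_{\lam_\alpha})\nabla\phi-\eta\nabla\phi .
\end{gathered}
\end{equation}

\begin{definition}[Bootstrap assumption]
We call $(q,h)$ \emph{trapped up to} $t_*\le0$ if $U^{q,h}$ exists up to that time (for $t<0$ if $t_*=0$) and $\|V\|_{t_*}\le\alpha^{6/5}$.
\end{definition}

For trapped parameters, \eqref{omega} and \eqref{Ubar} give, as $\alpha\to0$,
\begin{equation}\label{small}
|V|_{\bar r}\lesssim\alpha^{1/10}s^\theta\quad(r\le2),\qquad\|(f,0,g)\|_{t_*}=o(1)\|V\|_{t_*}.
\end{equation}
For two trapped solutions $V^1$ and $V^2$, they also give
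\begin{equation}\label{smalldiff}
\|(f^1-f^2,0,g^1-g^2)\|_{t_*}\le o(1)\|V^1-V^2\|_{t_*}+C\alpha^{1/5}|q^1-q^2| .
\end{equation}

\begin{lemma}\label{lem:Vtame}
Let $\tau=0$ and $R_0=\frac12$. For trapped parameters, $V$ is $(\sigma,\|V\|_{t_*}+\eps)$-tame, and $V^1-V^2$ is $(\sigma,\|V^1-V^2\|_{t_*}+|q^1-q^2|)$-tame. The constants are uniform.
\end{lemma}
\begin{proof}
For $r\ge s/10$ we have $\bar U=S+w$. By \eqref{Sbounds}, $S$ is $(0,1)$-tame and its residual is tame of size $\eps\hat r^{\sigma-4}\jb y^{-3/2}$. For $|t|\le R^2\le r^2$, \eqref{w} shows that the pair $w$ satisfies
\[
|\nabla^iw|+r^2|\nabla^i\partial_tw|\lesssim\alpha^{5/3}R^{b_l(1+2/\gamma)}r^{-i}\le\alpha^{5/3}R^\sigma r^{-i}.
\]
So the terms containing $w$ obey the tame bounds without any cancellation in $D_z^j$. Hence $\bar U$ and $E_1$ are tame of the sizes just given. The same holds for their $q$-derivatives, with $\eps$ replaced by $1$. Lemma~\ref{lem:tame} with $\iota=1$ gives the first claim.

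For the second, take $\iota=0$, $A=\bar\rho^1+\eta^2$ and $B=\nabla(\bar c^1+\phi^1)-\dot\xi^1$, where superscripts label the solutions. The source consists of $E_1^2-E_1^1$ and the divergence of products of $V^2$ with $\bar U^1-\bar U^2$ or $\dot\xi^1-\dot\xi^2$. It is tame of the required size by the first claim.
\end{proof}

\subsection{Dependence on the parameters}
We shall see that $V$ is given to first order by the following linear function of $q$, which is independent of $\alpha$:
\[
\T q=\sum_{k\ne l-1}e_k\Psi[a_k]-e_{l-1}\bigl(\Lambda+2(t+1)\partial_t\bigr)\Psi[a_l]+(x_0+\xi_p)\cdot\nabla\bQ_0-\partial_pS[0,0]\,p .
\]
Let $E'q$ be the part of the residual of $S[p,e_l]$ that is linear in $(p,e_l)$. The operator $\Lambda+2(t+1)\partial_t$ preserves solutions of $\Li_0V=0$, and $\bQ_0(y+x_0+\xi_p)$ is an exact solution in the moving frame. Therefore
\begin{equation}\label{Teq}
\Li_0\T q=-E'q,\qquad|\T q|\lesssim|q|(1+r^{-\gamma}).
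\end{equation}
For $r<1$, the potential of $\T q$ is
\[
\Psi\Bigl[\sum_{k\ne l-1}e_ka_k-e_{l-1}\bigl(2(t+1)a_l'-\gamma a_l\bigr)\Bigr]+x_0\cdot\nabla W_0-J_p .
\]
The function multiplying $e_k$ vanishes at $t=0$ to order exactly $k$, for $0\le k\le l$. Consequently,
\begin{equation}\label{basis}
\text{the lowest degree parts of the images of the coordinate vectors under $\T$ are a basis of $\J_{<\sigma}$.}
\end{equation}
For $-\frac12\le t_*<0$, consider the box and the inner product
\[
\A(t_*)=\bigl\{\tfrac12\sqrt{|t_*|}\le r\le\sqrt{|t_*|},\ 2t_*\le t\le t_*\bigr\},\qquad
\iint_{\A(t_*)}r^4\eta\tilde\eta+r^2\nabla\phi\cdot\nabla\tilde\phi .
\]
Orthogonality is preserved by rescaling. By \eqref{basis} and analyticity, $\T$ is injective on each box. Let $\Pi_{t_*}Z$ be the vector $q$ for which $\T q$ is the orthogonal projection of $Z$ onto the range of $\T$.

\begin{lemma}[Initial value]\label{lem:initial}
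Write $V(-1)=I(q)+\mathcal R_{L,x_0+\xi_p(-1)}h$. Then $I(0)=0$ and $\|\partial_qI\|_{-1}\lesssim1$. As $\alpha\to0$, $\partial_qI\to\T|_{t=-1}$ off the axis, uniformly in $|q|\le\eps$. In the norm $\|\cdot\|_{-1}$, the second term is $O(\|h\|_X)$ and is Lipschitz in $q$ with constant $O(\eps^2/\alpha)$.
\end{lemma}
\begin{proof}
At $t=-1$ we have $\omega\gtrsim1+\bar r^{-\gamma}$ and $\|\cdot\|_{-1}\lesssim\|\cdot\|_X$. Since $L\to1$ and the translation is $O(\eps)\ll\lam_\alpha(-1)$, the map $\mathcal R$ changes the weights by bounded factors. From $\Lambda\bQ_0=0$ and the formula for $\bar U$,
\[
|\Lambda U_0|_{\bar r}\lesssim\alpha(1+\bar r^{-\gamma}),\qquad|\nabla U_0|_{\bar r}\lesssim1+\bar r^{-1},
\]
and $\alpha^{-1}\Lambda U_0\to-\Lambda\Psi[a_l]$, $\nabla U_0\to\nabla\bQ_0$ off the axis. Now differentiate $I$, using $\partial_{e_{l-1}}\mathcal R=(\alpha L)^{-1}\mathcal R\Lambda$, \eqref{Theta} and Proposition~\ref{prop:profile}. The terms in which a derivative of $\mathcal R$ acts on $e_k\Theta_k$ have norm $O(\eps/\alpha)$. The others are bounded and converge to the corresponding terms of $\T$. The last assertion follows from the definition of $X^1$.
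\end{proof}

\subsection{The weighted estimate}

\begin{proposition}\label{prop:apriori}
Let $\alpha_n\to0$, and let $\Li_{\lam_{\alpha_n}}Z_n=F_n$ on $\R^d\times[-1,t_n^*)$. Write $\|\cdot\|=\|\cdot\|_{t_n^*}$, and assume that $\|Z_n\|<\infty$ and:
\begin{enumerate}
\item[(a)] $\|Z_n\|_{-1}+\|F_n\|\le C+o(1)\|Z_n\|$;
\item[(b)] either $t_n^*\le-\frac12$ for all $n$, or $\Pi_{t_n^*}Z_n=0$ for all $n$, or $t_n^*=0$ for all $n$;
\item[(c)] if $\tau=0$, then $Z_n$ is $(\sigma,\|Z_n\|+1)$-tame with uniform constants.
\end{enumerate}
Then $\|Z_n\|$ is bounded.

Suppose also that $t_n^*\ge-\frac12$, and that $Z_n(-1)\to\T q|_{t=-1}$ and $F_n\to-E'q$ off the axis, for some $q$. Then $Z_n-\T q\to0$ off the axis. In the last two cases of (b), $q=0$.
\end{proposition}

\begin{proof}
Suppose that $\|Z_n\|\to\infty$ along a subsequence. After division by $\|Z_n\|$, we have $\|Z_n\|=1$ and $\|Z_n\|_{-1}+\|F_n\|\to0$. Choose points $(y_n,t_n)$ where $|Z_n|_{\bar r}\ge\omega/2$, and denote values at these points by a subscript $n$. Along a further subsequence, one of three cases occurs. In each, the coefficients of the system converge, and we include the difference from their limit in the source.

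\case1 $\bar r_n/s_n\to0$. Then $|t_n|\sim s_n^2$. Rescale by $\bar r_n$ at time $t_n$, restrict to earlier times, and divide by $\omega_n$. Since $|\dot\lam_\alpha/\lam_\alpha|\lesssim|t|^{-1}$, the rescaled $\lam_\alpha$ converges to a constant $\lam\in[0,1]$. The rescaled weight converges to $(r+\lam)^{-\delta}$. By Lemma~\ref{lem:compact} and Proposition~\ref{prop:liouville}(ii), the limit is zero. But the chosen points converge to a point with $r+\lam=1$, where the limit has size at least $\frac12$.

\case2 $\bar r_n\gtrsim s_n$ and $s_n\to0$. Rescale by $s_n$ at time $0$ and divide by $s_n^\sigma$. The rescaled $\lam_\alpha$ tends to zero, and $t_n^*/s_n^2\to t^+\in[-1,0]$. By Lemma~\ref{lem:compact} and Remark~\ref{rem:tame}, we obtain a nonzero limit $J\in\J$ with
\[
|J|\le s^\sigma(s/r)^\delta\qquad\text{for }t<t^+.
\]
Letting $s\to\infty$ and using $\sigma\notin\Sigma$, we find $J\in\J_{<\sigma}$. If $t^+=0$, letting $s\to0$ gives $J=0$. If $t^+<0$, the second case of (b) holds. By \eqref{basis}, the rescaled range of $\T$ converges to $\J_{<\sigma}$. So $J$ is orthogonal to $\J_{<\sigma}$ on $\A(t^+)$, and again $J=0$.

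\case3 $r_n\gtrsim1$. Lemma~\ref{lem:compact}, with $t^-=-1$ and $K=\delta+\frac12$, shows that $Z_n\to0$ off the axis. The function $(1-\chi)\eta_n$ solves a heat equation with right side $\nabla\cdot\tilde f+\tilde f_0$. These terms come from $F_n$, from commutators supported in $1\le r\le2$, and from $\eta_n\nabla W_\lam+Q_\lam\nabla\phi_n=O(r^{-5/2})$. Hence $\sup\jb y^{3/2}(|\tilde f|+|\tilde f_0|)\to0$, and Duhamel's formula gives $\sup_{r\ge1}r^{3/2}|\eta_n|\to0$.

If $\tau>0$, the same argument for $(1-\chi)\nabla\phi_n$ gives $\sup_{r\ge1}r^{1/2}|\nabla\phi_n|\to0$. If $\tau=0$, this follows from $\nabla\phi_n=\nabla G*\eta_n$ and $|\eta_n|\lesssim r^{-2-\delta}$ for $r\le1$. This contradicts the choice of the points.

\medskip
So $\|Z_n\|$ is bounded. Under the additional assumptions, \eqref{Teq} and Lemma~\ref{lem:compact} give $Z_n-\T q\to0$. If $t_n^*\to0$ along a subsequence, then $\T q=O(s^\sigma)$ in the exterior, and $q=0$ by \eqref{basis}. Otherwise $\Pi_{t_n^*}Z_n\to q$, which gives $q=0$ in the second case of (b).
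\end{proof}

\section{Proof of the main theorems}

\subsection{Existence and stability}

\begin{proposition}[Trapped solutions]\label{prop:trapped}
Let $\alpha$ be small enough. For each $h$ with $\|h\|_{X^1}\le\eps^2$, there is exactly one $q=q(h)$ with $|q|\le\eps$ such that $(q,h)$ is trapped up to time $0$. Moreover $|q(h^1)-q(h^2)|\le C\|h^1-h^2\|_X$.
\end{proposition}

\begin{proof}
\step1 Improvement of the bootstrap bound. For small $\alpha$, all parameters trapped up to $t_*<0$ satisfy the following.
\begin{enumerate}
\item[(A)] If $t_*\le-\frac12$ or $\Pi_{t_*}V=0$, then $\|V\|_{t_*}\le\frac12\alpha^{6/5}$.
\item[(B)] If $t_*=-\frac12$, then $|\Pi_{t_*}V-q|\le\eps/2$.
\item[(C)] If $\Pi_{t_*}V=0$, then $|q|\le\eps/2$.
\end{enumerate}
Indeed, take a sequence of counterexamples with $\alpha_n\to0$ and $q_n/\eps_n\to\hat q$, and let $Z_n=V_n/\eps_n$. By \eqref{Ebar}, \eqref{small} and Lemmas~\ref{lem:Vtame} and \ref{lem:initial}, Proposition~\ref{prop:apriori} applies. So $\|V_n\|\lesssim\eps_n\ll\alpha_n^{6/5}$, which gives (A). At $q=0$ the residual has norm $O(\alpha^{4/3})=o(\eps)$. The convergence of $\partial_qE$ and $\partial_qI$ thus shows that the second part of Proposition~\ref{prop:apriori} applies with $\hat q$. This gives (B) and (C).

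\step2 Existence. Fix $h$. Let $\mathcal U$ be the set of $(q,t_*)$, with $|q|\le\eps$ and $-\frac12\le t_*<0$, for which $U^{q,h}$ exists on $[-1,t_*]$ and $\|V\|_{t_*}<\alpha^{6/5}$. For $t_*<0$ this norm is equivalent to $\sup_{t\le t_*}\|V(t)\|_X$. So $\mathcal U$ is relatively open, and $\Phi(q,t_*)=\Pi_{t_*}V$ is continuous on it.

Initially $\|V\|_{-1}\lesssim\eps$. By (A) and continuity in time, $(q,-\frac12)\in\mathcal U$ for all $|q|\le\eps$. By (B), $\Phi(\cdot,-\frac12)$ has Brouwer degree one at $0$.

Fix $t_1<0$. The zeros of $\Phi$ in $\mathcal U\cap\{t_*\le t_1\}$ form a compact set. To see this, note that a limit of zeros inherits the bound in (A), by continuous dependence and the continuation criterion, and so lies in $\mathcal U$. By (C), this set avoids $|q|=\eps$. Homotopy invariance of the degree now gives a zero with $t_*=t_1$. Let $t_1\to0$ and take a limit point $q$ of these zeros. By continuous dependence and continuation again, $(q,h)$ is trapped up to $0$.

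\step3 Uniqueness and Lipschitz dependence. If these fail, there are $\alpha_n\to0$ and parameters $(q_n^i,h_n^i)$, $i=1,2$, trapped up to $0$, with
\[
q_n^1\ne q_n^2,\qquad\|h_n^1-h_n^2\|_X=o(|q_n^1-q_n^2|),\qquad\frac{q_n^1-q_n^2}{|q_n^1-q_n^2|}\to\hat q .
\]
Let $Z_n=(V_n^1-V_n^2)/|q_n^1-q_n^2|$. By Proposition~\ref{prop:profile}, \eqref{smalldiff} and Lemmas~\ref{lem:Vtame} and \ref{lem:initial}, both parts of Proposition~\ref{prop:apriori} apply, with $t_n^*=0$ and with $\hat q$. So $\hat q=0$, although $|\hat q|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix a small $\alpha$, and let $e_k(h)$ be the components of $q(h)$. Undoing the symmetry $\mathcal R_{L,x_0}$ gives the solution in the theorem, with $T=L^2$ and $x_*=Lx_0$. The bootstrap bound controls it away from $x_*$. By \eqref{Ubar} and \eqref{small},
\[
|U^{q,h}-\bQ_{\lam_{\alpha+e_l}}|_{\bar r}\lesssim s^\theta\qquad(r\le2).
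\]
This proves \eqref{H}, \eqref{rate} and (i).

By Lemma~\ref{lem:Psi}, the $\Theta_k$ are linearly independent on $\{1\le|x|\le2\}$. The pairs that are $L^2$-orthogonal to them on this annulus form a closed complement of their span in $X^1$. Restricting $h$ to this complement gives a Lipschitz graph of codimension $l-1$, which is (ii).

By \eqref{Ubar} and \eqref{Theta}, the density of $U_0+\sum e_k\Theta_k$ is positive whenever $|e_k|\le\eps$. Choose $h$ so that adding it multiplies the density of $U_0$ by $\chi(x/R)$. If $\tau>0$, cut off the radial field $\nabla c$ in the same way. Then $\|h\|_{X^1}=O(R^{-1/2})$. For large $R$, this $h$ lies in the complement and vanishes on the supports of the $\Theta_k$. This gives (iii).
\end{proof}

\subsection{Quantization}
Let $U=(\rho,c)$ satisfy the hypotheses of Theorem~\ref{thm2}, with $(x_*,T)=(0,0)$. The letters $\sigma,\delta,\theta,\omega,\alpha$ are now free. Fix $N\ge1$. Given $p$, we work in the variable $y=x-\xi_p(t)$ and put
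\[
\zeta(t)=x(t)-\xi_p(t),\qquad\ell(t)=\lam(t)+|\zeta(t)| .
\]
Suppose that $t_n\to0$, $R_n\to0$ and $\ell(t_n)\lesssim R_n$. Along a subsequence, $(\lam,\zeta)(t_n)/R_n\to(\lam',\zeta')$. By \eqref{H}, the pair $U(t_n)$ rescaled by $R_n$ then converges to $\bQ_{\lam'}(\cdot-\zeta')$ away from $\zeta'$. This limit is determined by its tail: for $a'\in\R$,
\begin{equation}\label{tail}
\nabla\bigl(W_{\lam'}(y-\zeta')-W_0+a'r^{-\gamma}\bigr)=o(r^{-\gamma-1})\ \text{ as }r\to\infty
\quad\Longrightarrow\quad\zeta'=0,\ \ \lam'^\gamma=a'.
\end{equation}
This follows from Lemma~\ref{lem:W}, since a nonzero $\zeta'$ contributes a term of exact order $r^{-2}$.

\begin{lemma}[The blowup is of type II]\label{lem:typeII}
We have $\ell(t)=o(\sqrt{|t|})$.
\end{lemma}
\begin{proof}
Since $\xi_p=O(|t|)$, we may take $p=0$. Suppose that $R_n=\ell(t_n)\gtrsim\sqrt{|t_n|}$ with $t_n\to0$. Let $\varphi_n=\varphi(x/R_n)$, where $\varphi\in C_c^\infty$. Then
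\[
\frac d{dt}\int\rho\varphi_n=\int\rho\Delta\varphi_n+\rho\nabla c\cdot\nabla\varphi_n .
\]
The right side vanishes for every translate of a steady state. By \eqref{H}, uniformly for $t_n\le t<0$, it is therefore bounded by
\[
o(1)\int_{|x|\lesssim R_n}\bigl(R_n^{-2}|x-x(t)|^{-2}+R_n^{-1}|x-x(t)|^{-3}\bigr)dx=o(R_n^{d-4}).
\]
Integrating over $(t_n,0)$ and using \eqref{H} as $t\to0$, we get $\int(\rho(t_n)-Q_0)\varphi_n=o(R_n^{d-2})$. So $Q_{\lam'}(\cdot-\zeta')=Q_0$, which is impossible because $\lam'+|\zeta'|=1$.
\end{proof}

The next lemma carries a bound from the exterior into the core.

\begin{lemma}[Inner estimate]\label{lem:inner}
Let $V=U-S[p,\alpha]$ and $\omega=s^\sigma(s/r)^\delta$, where $0<\sigma\le N$ and $\gamma<\delta<\frac72$. If $\alpha\ne0$, assume that $(\sigma,\delta)=(1+\theta)(b_l,\gamma)$ with $\theta b_l\le\kappa$. Suppose either that $V=O(s^\sigma)$ in the exterior, or that $\alpha=0$ and $\sigma=\kappa$. Then $\min(1,|V|)\lesssim\omega$ near $s=0$.
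\end{lemma}

\begin{proof}
Fix a small $s_0$, and put
\[
\omega^{(n)}=(s^\sigma+\tfrac1n)(s/r)^\delta,\qquad M_n=\sup_{s\le s_0}\frac{\min(1,|V|)}{\omega^{(n)}}\le n .
\]
It suffices to bound $M_n$. Suppose that $M_n\to\infty$. Choose points $(y_n,t_n)$ with
\[
\varepsilon_n:=M_n\omega^{(n)}(y_n,t_n)\le2\min(1,|V|)(y_n,t_n).
\]
Then $\omega\to0$ at these points. So $s_n\to0$, and $m_0\to0$ there, since $m_0=|\alpha|\omega^{1/(1+\theta)}$ if $\alpha\ne0$.

We claim that $\ell(t_n)=o(r_n)$. Otherwise $r_n\lesssim\ell(t_n)=o(\sqrt{|t_n|})$ along a subsequence. Rescale by $\ell(t_n)$ at time $t_n$. Then $S$ converges to $\bQ_0$, and the definition of $M_n$ gives $\min(1,|\bQ_{\lam'}(\cdot-\zeta')-\bQ_0|)\lesssim r^{-\delta}$. Since $\lam'+|\zeta'|=1$ and $\delta>\gamma$, this contradicts \eqref{tail}.

By the claim and \eqref{H}, $|V|(y_n,t_n)\to0$, so $\varepsilon_n\to0$. Rescale by $r_n$ at time $t_n$. On compact sets off the axis, $M_n\omega^{(n)}\lesssim\varepsilon_n$, and hence $|V|\le M_n\omega^{(n)}$ there. The pair $V$ satisfies \eqref{Veq} with $S$ and $\bQ_0$ in place of $\bar U$ and $\bQ_{\lam_\alpha}$. By \eqref{Sbounds}, the residual has size $O(\omega)=o(\varepsilon_n)$ on these sets, and the other sources have size $o(|V|)$. So Lemma~\ref{lem:compact} applies to $V/\varepsilon_n$ in the two cases below where we use it, and gives a nonzero limit.

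If $r_n/s_n\to0$, the limit is bounded by $r^{-\delta}$. This contradicts Proposition~\ref{prop:liouville}(ii).

Let $r_n\gtrsim s_n$. If $V=O(s^\sigma)$ in the exterior, then $M_n$ is bounded, a contradiction. Otherwise $\sigma=\kappa<1$, and we center the rescaling at time $0$. The limit is an element of $\J$ bounded by $C(1+s^\kappa)(s/r)^\delta$ for all $t<0$. Its degrees must lie in $[0,\kappa]$, which does not meet $\Sigma$. So it vanishes, again a contradiction.
\end{proof}

\begin{lemma}[Improvement of the expansion]\label{lem:improve}
Let $\kappa\le\sigma_0<\sigma\le\min(\sigma_0+\frac\kappa{16},N)$, with $\sigma_0,\sigma\notin\Sigma\cup\mathbb Z$. Suppose that $V=U-S[p,0]$ is $O(s^{\sigma_0})$ in the exterior. Then there is $J\in\J$, with degrees in $(\sigma_0,\sigma)$, such that $V-J=O(s^\sigma)$ in the exterior.
\end{lemma}

\begin{proof}
\step1 Setup. By Lemma~\ref{lem:inner}, for some $C_0$ and all $s\le s_0$,
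\[
\min(1,|V|)\le\omega_0:=C_0s^{\sigma_0}(s/r)^{16/5}.
\]
Put $\omega_1=s^\sigma(s/r)^{17/5}$, so that $\omega_0^{17/16}\lesssim\omega_1$. Let $\mathcal G=\{s\le s_0,\ \omega_0<1\}$, with $s_0$ so small that $\mathcal G$ contains $\{r\ge s/10,\ s\le s_0\}$. On $\mathcal G$ we have $|V|\le\omega_0$. By \eqref{Sbounds} and the analogue of \eqref{Veq}, $\Li_0V=(f,f_0,g)$ with
\begin{equation}\label{src}
r^3|f|+r^4|f_0|+r^2|g|\lesssim s^N+r^\kappa\omega_0+\omega_0^2\lesssim\omega_1\quad\text{on }\mathcal G.
\end{equation}
Take $t_n^*\uparrow0$. Let $J^n$ be the orthogonal projection of $V$ onto $\J_{<\sigma}$ on $\A(t_n^*)$, and let
\[
M_n=\sup_{\mathcal G\cap\{t\le t_n^*\}}|V-J^n|/\omega_1<\infty .
\]
Looking at one fixed box shows that $J^n=O(1+M_n)$ in $\J_{<\sigma}$. If $M_n$ has a bounded subsequence, a corresponding limit $J$ of $J^n$ satisfies $|V-J|\lesssim\omega_1$ on $\mathcal G$. Then $J=O(s^{\sigma_0})$ in the exterior, so its degrees exceed $\sigma_0$, and the lemma follows.

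\step2 Suppose that $M_n\to\infty$. Every limit of $J^n/M_n$ lies in $\J_{<\sigma}$ and is $O(s^\sigma)$ in the exterior, so $J^n/M_n\to0$. Hence points $(y_n,t_n)$ at which $|V-J^n|\ge M_n\omega_1/2$ satisfy $s_n\to0$.

\case1 $r_n/s_n\to0$. On $\A(-s_n^2)$ we have $|J^n|\lesssim s_n^{\sigma_0}+M_ns_n^\sigma$. By scaling, equivalence of norms on $\J_{<\sigma}$ and \eqref{modebound}, at the chosen points
\[
|J^n|\lesssim(s_n^{\sigma_0}+M_ns_n^\sigma)(s_n/r_n)^\gamma\lesssim\omega_0+o(M_n\omega_1).
\]
So $M_n\omega_0^{17/16}\lesssim M_n\omega_1\lesssim\omega_0$ there, and $\omega_0(y_n,t_n)\to0$. After rescaling by $r_n$ at time $t_n$, the sets $\mathcal G$ therefore exhaust $\Omega_0\times(-\infty,0]$. By \eqref{src} and Lemma~\ref{lem:compact}, $(V-J^n)/(M_n\omega_1(y_n,t_n))$ converges to a nonzero ancient solution bounded by $r^{-17/5}$. This contradicts Proposition~\ref{prop:liouville}(ii).

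\case2 $r_n\gtrsim s_n$. If $\tau=0$, we first verify \eqref{far}. Since $U$ blows up only at the origin, Lemma~\ref{lem:tame} with $b=\sigma_0$ shows that $V$ is $(\sigma_0,1)$-tame. By the product rule and \eqref{Sbounds}, $\nabla\cdot f+f_0$ is then tame of size $\hat r^{\sigma-4}\jb y^{-3/2}$. The potential $\chi J^n$ produces a smooth source of size $O(M_n)$, supported in $1\le r\le2$. A second use of Lemma~\ref{lem:tame}, with $\iota=0$, shows that $V-\chi J^n$ is $(\sigma,M_n)$-tame. So Remark~\ref{rem:tame} applies.

For all $\tau\ge0$, rescale $V-J^n$ by $s_n$ at time $0$ and divide by $M_ns_n^\sigma$. By Lemma~\ref{lem:compact}, there is a nonzero limit in $\J$, bounded by $\omega_1$ for $t<t^+=\lim t_n^*/s_n^2$. Its growth places it in $\J_{<\sigma}$. If $t^+=0$, its decay at $s=0$ forces it to vanish. If $t^+<0$, it is orthogonal to $\J_{<\sigma}$ on $\A(t^+)$. Both are contradictions.
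\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Choose a finite sequence $\kappa=\sigma_0<\sigma_1<\cdots$ outside $\Sigma\cup\mathbb Z$, ending in $(N-1,N]$. Take the gaps to be at most $\kappa/16$, and so small that each contains at most one point of $\Sigma$. By Lemma~\ref{lem:inner}, $U-S[0,0]=O(s^{\sigma_0})$ in the exterior.

Suppose that $U-S[p,0]=O(s^{\sigma_i})$ in the exterior. Lemma~\ref{lem:improve} gives a term $J$ which is zero or homogeneous of a degree $b\in(\sigma_i,\sigma_{i+1})$. Write
\[
J=J_{p'}-\alpha\Psi[(-t)^l].
\]
The second term can occur only if $b=b_l$, and then $l\ge2$ because $b>0$. By \eqref{update} and Lemma~\ref{lem:Psi},
\[
U-S[p+p',\alpha]=O(s^{\sigma_{i+1}})\quad\text{in the exterior}.
\]
Here the change of frame alters $J$ only by $O(s^{b+1})$. We replace $p$ by $p+p'$, and continue as long as $\alpha=0$.

\case1 For some $N$, a coefficient $\alpha\ne0$ appears. Lemma~\ref{lem:inner} with a small $\theta>0$ gives
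\[
\min(1,|U-S[p,\alpha]|)\lesssim(s^{2l}r^{-\gamma})^{1+\theta}.
\]
Take any $t_n\to0$, and rescale by $R_n=\max(\ell(t_n),|t_n|^{l/\gamma})=o(\sqrt{|t_n|})$. Along a subsequence, $|t_n|^{l/\gamma}/R_n\to\nu\in[0,1]$. The gradient of the rescaled $c_S$ converges to $\nabla(W_0-\alpha\nu^\gamma r^{-\gamma})$. So \eqref{tail} gives $\zeta'=0$ and $\lam'^\gamma=\alpha\nu^\gamma$. Since $\max(\lam'+|\zeta'|,\nu)=1$, it follows that $\nu>0$ and $\alpha>0$. The sequence $t_n$ was arbitrary, so
\[
\lam(t)\sim\alpha^{1/\gamma}|t|^{l/\gamma},\qquad x(t)=\xi_p(t)+o(\lam(t)).
\]
This is alternative (i).

\case2 For every $N$, all the coefficients $\alpha$ vanish. Lemma~\ref{lem:inner} with $\delta=\frac{16}5$ then gives $\min(1,|U-S[p,0]|)\lesssim s^{\sigma+\delta}r^{-\delta}$ for some $\sigma>N-1$. If $\ell(t_n)/|t_n|^{N/7}\to\infty$, rescaling by $\ell(t_n)$ would give $\bQ_{\lam'}(\cdot-\zeta')=\bQ_0$ with $\lam'+|\zeta'|=1$. Hence $\lam\le\ell\lesssim|t|^{N/7}$ for every $N$. This is alternative (ii).
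\end{proof}

\appendix

\section{The steady state and the radial solutions}\label{appA}

\begin{proof}[Proof of Lemma~\ref{lem:W}]
Let $W$ be a smooth radial solution of $-\Delta W=e^W$, and put $u=-rW'$. Then $r^2e^W=(d-2)u+ru'$. The phase plane analysis in \cite[Lemma A.1 and its proof]{HQSW}, where $u$ is called $q$, gives
\[
0<u<2,\qquad0<ru'<\tfrac\gamma2u(2-u),\qquad u=2-Cr^{-\gamma}+O(r^{-2\gamma}\log r),\quad C>0 .
\]
Hence $2+rW'>0$ and $r^2e^W<(d-2)u+\gamma(2-u)<2(d-2)$. Rescale so that $C=\gamma$. Integrating $W'=-u/r$, and using $r^2e^W\to2(d-2)$ and $\gamma>2$, we get $W-W_0+r^{-\gamma}=O(r^{-\gamma-2})$. Since $(\Delta+Q_0)r^{-\gamma}=0$, interior estimates give the bounds for the derivatives.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Psi}]
The recursion for the coefficients gives $|c_j|\lesssim j^{-2}(|c_{j-1}|+|c_{j-2}|)$. So $r^\gamma\Psi[e^{-nt}]$ is entire for each integer $n\ge0$. The first claim follows, since $a_k$ is a combination of these exponentials and $a_k=(-t)^k+O(t^{k+1})$.

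It suffices to prove the decay for $\Psi[e^{-nt}]$. For $n=0$ the potential is $r^{-\gamma}$, so let $n\ge1$. Put $\mu=\eta/Q_0-\phi$.

If $\tau>0$, write $\mu=e^{-nt}r^{-(d-3)/2}u(r)$ and $\phi=e^{-nt}r^{-(d-1)/2}v(r)$. Then $\Li_0V=0$ reads
\[
u''+nu+nv/r=O(r^{-2})u,\qquad v''+\tau nv+2(d-2)u/r=O(r^{-2})v .
\]
The quantity $\E=2(d-2)(u'^2+nu^2+2nuv/r)+n(v'^2+\tau nv^2)$ is coercive for large $r$ and satisfies $\E'=O(r^{-2})\E$. So $u$, $v$ and all their derivatives are bounded for $r\ge1$. Thus $\phi$, $\eta$ and their derivatives are $O(r^{-(d-1)/2})$.

If $\tau=0$, let $v=\partial_r\phi$. Integrating $\partial_t\eta=\nabla\cdot(Q_0\nabla\mu)$ from the origin gives
\[
-nv=\partial_tv=-Q_0\partial_r\mu=v''+\tfrac{d+1}rv'+\tfrac{3d-5}{r^2}v .
\]
This is a Bessel equation, so $v$ and its derivatives are $O(r^{-(d+1)/2})$.

Finally, the pairs $\Psi[e^{-nt}]|_{t=-1}$ are nonzero and analytic in $r$. They are eigenfunctions, with distinct eigenvalues, of a differential operator, which acts on $(\eta,\nabla\phi)$ if $\tau>0$ and on $v$ if $\tau=0$. So they are linearly independent on every annulus, and the same is true of the $\Psi[a_k]|_{t=-1}$.
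\end{proof}

\section{Finite differences in the far field}\label{appB}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Assume the bounds for differences of order at most $j$. Put
\[
\vartheta=b-\min(2j+2,\sigma),\qquad M'=MR^{b-\vartheta}.
\]
Then $\vartheta>-1$, and $\vartheta$ is not a positive integer. The equation and the Leibniz rule give
\[
|\nabla^iD_z^j\partial_t\eta|\lesssim M\hat r^{b-4-i}\jb y^{-3/2}(R/\hat r)^{\min(2j,\sigma)}.
\]
Integrating over a time interval of length $z\le R^2$, we obtain the required bound for the density:
\begin{equation}\label{etabound}
|\nabla^iD_z^{j+1}\eta|\lesssim M'\hat r^{\vartheta-2-i}\jb y^{-3/2}.
\end{equation}

Fix $t$ and $z$. Normalize $D_z^{j+1}\phi$ to have mean zero on $R\le r\le2R$, and let $\psi=(1-\chi(y/R))D_z^{j+1}\phi$. On that annulus, the bounds for $j=0$ give $|\nabla^i\psi|\lesssim M'R^{\vartheta-i}$. So $\Delta\psi$ obeys the bound \eqref{etabound} everywhere. Since $\nabla\psi\to0$ at infinity,
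\[
\nabla\psi(y)=-\int\nabla G(y-y')\Delta\psi(y')\,dy'.
\]
We claim that $|\nabla\psi|\lesssim M'\hat r^{\vartheta-1}\jb y^{-1/2}$. If $r\ge\frac12$ or $\vartheta<1$, this follows directly from the integral.

Otherwise let $k$ be the integer with $k<\vartheta-1<k+1$. Since $\psi$ vanishes near the origin, we may subtract from $\nabla G(y-y')$ its Taylor polynomial of order $k$ in $y$ at $0$ without changing the integral. The new kernel is $O(r^{k+1}|y'|^{-d-k})$ for $|y'|\ge2r$, and $O(|y-y'|^{1-d}+r^k|y'|^{1-d-k})$ for $|y'|\le2r$. By the choice of $k$, both regions contribute $O(M'r^{\vartheta-1})$, which proves the claim.

Interior estimates for the Laplace equation give the higher derivatives. This completes the induction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDPM} F. Buseghin, J. D\'avila, M. del Pino, M. Musso, Finite-time blow-up for the three dimensional axially symmetric Keller--Segel system, arXiv:2508.08103.
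\bibitem{CHS} L. Caffarelli, R. Hardt, L. Simon, Minimal surfaces with isolated singularities, \emph{Manuscripta Math.} 48 (1984).
\bibitem{CNNZ} T. T. Cao, V. T. Nguyen, N. Nouaili, H. Zaag, Nonradial blowup for the 3D Keller--Segel system, arXiv:2612.48098.
\bibitem{CM} T. H. Colding, W. P. Minicozzi II, Optimal bounds for ancient caloric functions, \emph{Duke Math. J.} 170 (2021).
\bibitem{Co17} C. Collot, Nonradial type II blow up for the energy-supercritical semilinear heat equation, \emph{Anal. PDE} 10 (2017).
\bibitem{Co18} C. Collot, Type II blow up manifolds for the energy supercritical semilinear wave equation, \emph{Mem. Amer. Math. Soc.} 252 (2018).
\bibitem{CGMN22} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Refined description and stability for singular solutions of the 2D Keller--Segel system, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{CGMN23} C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher, \emph{J. Funct. Anal.} 285 (2023).
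\bibitem{HV94} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, \emph{C. R. Acad. Sci. Paris} 319 (1994).
\bibitem{HV97} M. A. Herrero, J. J. L. Vel\'azquez, A blow-up mechanism for a chemotaxis model, \emph{Ann. Scuola Norm. Sup. Pisa} 24 (1997).
\bibitem{HNS} T. Y. Hou, V. T. Nguyen, P. Song, Axisymmetric type II blowup solutions to the three-dimensional Keller--Segel system, arXiv:2502.19775.
\bibitem{HQSW} T. Y. Hou, X. Qin, P. Song, Z. Wang, On the stability of type II blowup for the Keller--Segel system in high dimensions, arXiv:2609.16467.
\bibitem{JL} D. D. Joseph, T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Rational Mech. Anal.} 49 (1973).
\bibitem{KS} E. F. Keller, L. A. Segel, Initiation of slime mold aggregation viewed as an instability, \emph{J. Theoret. Biol.} 26 (1970).
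\bibitem{LSZ} T. Li, Y. Sun, K. Zhang, Nonradial stability of an infinite family of self-similar blow-up profiles for the three-dimensional Keller--Segel equation, arXiv:2609.06479.
\bibitem{LZ} Z. Li, T. Zhou, Nonradial stability of self-similar blowup to Keller--Segel equation in three dimensions, arXiv preprint (2025).
\bibitem{LinZ} F. Lin, Q. S. Zhang, On ancient solutions of the heat equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{Ma} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity, \emph{Contemp. Math.} 446 (2007).
\bibitem{MP} R. Mazzeo, F. Pacard, A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis, \emph{J. Differential Geom.} 44 (1996).
\bibitem{Mi} N. Mizoguchi, Blow-up rate of type II and the braid group theory, \emph{Trans. Amer. Math. Soc.} 363 (2011).
\bibitem{MS} N. Mizoguchi, T. Senba, Type II blowup solutions to a parabolic-elliptic system, \emph{Adv. Math. Sci. Appl.} 17 (2007).
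\bibitem{Sch} R. Schweyer, Stable blow-up dynamic for the parabolic-parabolic Patlak--Keller--Segel model, arXiv:1403.4975.
\bibitem{Se} J. Serra, Regularity for fully nonlinear nonlocal parabolic equations with rough kernels, \emph{Calc. Var. PDE} 54 (2015).
\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. PDE} 5 (1997).
\bibitem{St} M. Stolarski, Existence of mean curvature flow singularities with bounded mean curvature, \emph{Duke Math. J.} 172 (2023).
\bibitem{W13} M. Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, \emph{J. Math. Pures Appl.} 100 (2013).
\bibitem{W20} M. Winkler, Blow-up profiles and life beyond blow-up in the fully parabolic Keller--Segel system, \emph{J. Anal. Math.} 141 (2020).
\end{thebibliography}

\end{document}
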